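\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\co}{\colon}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Smooth structures on four-dimensional Busemann G-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Busemann G-space is a complete, locally compact length space whose shortest
paths can be locally prolonged and do not branch. P.~Thurston showed that a
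four-dimensional G-space is a topological manifold.

We prove that it is smoothable. Hence a connected topological 4-manifold carries
a G-space metric if and only if it carries a smooth structure. Moreover, the smooth
structure of a compact G-space is stable: every closed Riemannian 4-manifold that is
sufficiently Gromov--Hausdorff close to it, in terms of a lower bound on the
injectivity radius, is diffeomorphic to it. No assumptions on curvature, volume,
convexity of balls, or differentiability of distances are made.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the differential topology of G-spaces. These spaces were
introduced by H.~Busemann \cite{Bu} in order to develop the geometry of geodesics
without coordinates. His axioms require only that shortest paths exist, can be
prolonged locally, and do not branch. Complete Riemannian manifolds and
complete reversible Finsler manifolds are examples. A basic problem is to find
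how much of the structure of these examples can be recovered from the axioms.

The topological part of the problem is Busemann's conjecture that a
finite-dimensional G-space is a manifold. It was proved by Busemann in
dimensions up to two, by B.~Krakus \cite{Kr} in dimension three, and by
P.~Thurston \cite{Th} in dimension four, see the survey \cite{HR}. Recently
T.~Fujioka and S.~Gu \cite{FG3} proved it for G-spaces whose small balls are convex.

The differential part asks for a smooth structure. In dimensions up to three
every manifold has one. In dimension four this is false, and the answer does not
follow from Thurston's theorem. Differentiable structures on G-spaces have been
constructed under additional hypotheses: regularity of the
distance function \cite{Po}, curvature bounds in the sense of Alexandrov \cite{Be},
or comparison conditions of Finsler type \cite{FG2}. Such hypotheses give
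infinitesimal control of the distance function, and the axioms alone
provide no evident substitute for it. As far as we know, it has been open whether a
four-dimensional G-space must be smoothable. We show that the answer is affirmative.

\subsection*{Definitions and statement of the results}
A \emph{G-space} is a complete, locally compact length space $(X,d)$ with the following two
properties.
\begin{enumerate}
\item[(G1)] Every point has a neighborhood such that, for all distinct $x,y$ in this
neighborhood, there is $z\ne y$ with $d(x,y)+d(y,z)=d(x,z)$.
\item[(G2)] If $x\neq y$, $d(x,y)+d(y,z_i)=d(x,z_i)$ for $i=1,2$, and $d(y,z_1)=d(y,z_2)$,
then $z_1=z_2$.
\end{enumerate}
Dimension always means covering dimension.

\begin{theorem}\label{t:smooth}
Every four-dimensional G-space is homeomorphic to a smooth manifold.
\end{theorem}

The theorem does not assert that the distance function is differentiable.
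Since every smooth manifold has a complete Riemannian metric, we obtain
a topological classification of four-dimensional G-spaces.

\begin{corollary}\label{c:class}
A connected topological 4-manifold without boundary is homeomorphic to a G-space
if and only if it is smoothable.
\end{corollary}

For example, Freedman's manifold $E_8$ carries no G-space metric, see \cite{FQ}. Neither does
$E_8\#E_8$, which is not smoothable by Donaldson's theorem \cite{Do} although its
Kirby--Siebenmann invariant vanishes.

A topological 4-manifold may have infinitely many smooth structures.
Our second result says that Riemannian approximations of a G-space can realize
only one of them, as long as their injectivity radii stay away from zero.
We write $d_{GH}$ for the Gromov--Hausdorff distance and $\inj_M$ for the injectivity radius of $M$.

\begin{theorem}\label{t:stable}
Every compact four-dimensional G-space $X$ has a smooth structure with the
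following property. For every $i_0>0$ there is $\de>0$ such that every
closed connected Riemannian 4-manifold $M$ with $\inj_M\ge i_0$ and $d_{GH}(M,X)<\de$
is diffeomorphic to $X$.
\end{theorem}

If $X$ is itself Riemannian, one can take $M=X$. Hence the structure in
Theorem~\ref{t:stable} is diffeomorphic to the given one, and we get the following.

\begin{corollary}\label{c:riem}
Suppose that closed connected Riemannian 4-manifolds $M_k$ with $\inj_{M_k}\ge i_0>0$
converge in the Gromov--Hausdorff sense to a closed Riemannian 4-manifold $M$.
Then $M_k$ is diffeomorphic to $M$ for all large $k$.
\end{corollary}

This conclusion is known under a lower Ricci curvature bound \cite{AC,CC}. For
singular limits with a lower sectional curvature bound see \cite{PW}.
Without curvature bounds, the controlled topology methods of \cite{GPW}
produce homeomorphisms, which in dimension four carry no smooth information.
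A topological stability theorem for nonpositively curved G-spaces is proved in \cite{FG1}.
Theorem \ref{t:stable} does not settle the four-dimensional case of the diffeomorphism
finiteness theorem of \cite{GPW} for manifolds with bounded injectivity radius and volume,
because geodesics in a limit of such manifolds may branch.

The proofs start from an elementary observation. A level set of
$d(a,\cdot)+d(b,\cdot)$ is star-shaped with respect to both $a$ and $b$.
Therefore the transition between polar coordinates centered at $a$ and at $b$
splits into maps that are essentially one-dimensional or three-dimensional.
Such maps can be approximated by diffeomorphisms, also in families.
Approximation of individual transition maps would not be enough to build an atlas.
We use the whole family of polar coordinate systems, parametrized by
their centers, together with a procedure for cutting off $C^0$-small smooth
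isotopies. Families of charts are a standard tool of smoothing theory
\cite{KS}, and the cut-off procedure is a smooth variant of the wrapping trick of
R.~Edwards and R.~Kirby \cite{EK}.

\subsection*{Organization of the paper}
Section \ref{sec:spheres} contains the facts about G-spaces and three-dimensional topology that we need,
and the construction of polar coordinates. The approximation of transition maps,
Proposition \ref{p:transition}, is proved in Section \ref{sec:transition}.
Section \ref{sec:cutoff} deals with small isotopies and is independent of the other sections.
Theorem \ref{t:smooth} is proved in Section \ref{sec:smooth}
and Theorem \ref{t:stable} in Section \ref{sec:stability}.

\section{Spheres and ellipsoids}\label{sec:spheres}

Let $X$ be a four-dimensional G-space. By \cite{Th}, it is a connected topological
4-manifold. Connected noncompact 4-manifolds are smoothable by Quinn's theorem
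\cite[Theorem 8.2]{FQ}. So from now on we assume that $X$ is compact.

We denote open balls, closed balls and spheres in $X$ by $B_r(x)$, $\overline B_r(x)$ and $S_r(x)$.
A \emph{segment} is a shortest path parametrized by arc length.
By compactness the neighborhoods in (G1) have a uniform size. Hence, after
rescaling the metric, we may assume the following, see \cite[Ch.~I]{Bu}.
Any two points $x,y$ with $d(x,y)\le100$ are joined by a unique segment $[xy]$.
If $x\ne y$, then $[xy]$ is the initial part of a unique segment of length $100$, which we call
a \emph{ray} from $x$. By uniqueness and compactness, segments and rays depend
continuously on $x$ and $y$. In particular $\overline B_{100}(x)$ is a cone over $S_1(x)$.

\begin{lemma}\label{l:ellipsoid}
Let $d(a,b)\le3$ and
$$
 s(x)=d(a,x)+d(x,b)-d(a,b).
$$
For every $t\in(0,20]$, every ray from $a$ meets the set $\{s=t\}$ in exactly one point.
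This point depends continuously on $a$, $b$, the ray and $t$, and its distance from $a$ is
strictly increasing in $t$. The same holds for rays from $b$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a ray from $a$. The function $s\circ\gamma$ vanishes at $0$, is nondecreasing
by the triangle inequality, and exceeds $20$ on $[24,100]$.
Suppose that it takes equal values at $u<u'\le24$. Then
$$
 d(\gamma(u),b)=d(\gamma(u),\gamma(u'))+d(\gamma(u'),b).
$$
By (G2) we get $b=\gamma(u'+d(\gamma(u'),b))$. Hence $\gamma(u')\in[ab]$ and $s(\gamma(u'))=0$.
So $s\circ\gamma$ is strictly increasing where it takes values in $(0,20]$.
Continuity follows from uniqueness and compactness.
\end{proof}

Thus radial projections identify the ellipsoid $\{s=t\}$ with both $S_1(a)$ and $S_1(b)$.
The next lemma belongs to the circle of ideas of \cite{Th}. We include a proof
that uses only the statement that $X$ is a manifold.

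\begin{lemma}\label{l:sphere}
For every $p\in X$, the sphere $Y=S_1(p)$ is homeomorphic to $S^3$.
\end{lemma}

\begin{proof}
Since a punctured ball centered at $p$ is the product of $Y$ and an interval, $Y$ is an ANR
homology 3-manifold with the homology of $S^3$.
Pick $q$ with $d(p,q)=1/2$ and let $f=d(q,\cdot)|_Y$. This function attains its minimum
$1/2$ and its maximum $3/2$ at unique points $y_-$ and $y_+$.

For $y\in Y$ and $|t|\le1/4$, let $y_t$ be the point at distance $f(y)+t$ from $q$
on the ray from $q$ through $y$. Let $T_t(y)\in Y$ be the radial projection of $y_t$ from $p$.
Then
$$
 d(y_t,T_t(y))=|d(p,y_t)-1|\le|t| .
$$
If equality holds for some $t\ne0$, then $y$ and $y_t$ lie on one ray from $p$,
and (G2) implies that $y=y_\pm$. Therefore $T_0=\id$, the points $y_\pm$ are fixed by $T_t$, and
\begin{equation}\label{e:push}
 f(T_{-t}(y))<f(y)<f(T_t(y))\qquad\text{for $t>0$, $y\ne y_\pm$.}
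\end{equation}

Let $c\in(1/2,3/2)$, $A=\{f\le c\}$, $A'=\{f\ge c\}$ and $\Sigma=A\cap A'$.
By \eqref{e:push}, the homotopy $T_{-t}$ instantly pushes $A$ into the open set $\{f<c\}$.
Hence $A$ is an ANR and its local homology vanishes at the points of $\Sigma$.
So $A$ is a homology 3-manifold with boundary $\Sigma$. By Mitchell's theorem \cite{Mi},
$\Sigma$ is a homology 2-manifold, and therefore a closed surface \cite[V.16.32]{Br}.
Iterations of $T_{-1/4}$ deform $A$, within itself, into any given neighborhood of $y_-$.
Hence $A$ is contractible. Similarly $A'$ is a contractible ANR.
The Mayer--Vietoris sequence now shows that $\Sigma$ is a 2-sphere.

By \eqref{e:push}, $f$ is open on $Y\setminus\{y_\pm\}$. We claim that it is \emph{0-regular}, that is,
any two points $x_1,x_2$ of one fiber $f^{-1}(c)$ that are sufficiently close to a given point $x\ne y_\pm$
can be joined in this fiber by a path staying close to $x$.
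Fix a small $t>0$. If $x_1,x_2$ are close enough to $x$, then $T_t(x_1)$ and $T_t(x_2)$
are joined by a small path in $\{f>c\}$. Adding the tracks of $x_1$ and $x_2$ under the homotopy, we get a small path from
$x_1$ to $x_2$ whose interior lies in $\{f>c\}$. There is a similar path whose interior lies in $\{f<c\}$.
The two paths bound a small singular disc in $Y$. The preimage of $f^{-1}(c)$ in the disc
separates the two open boundary arcs, so it contains a continuum joining their endpoints.
Thus $x_1$ and $x_2$ lie in a small connected subset of the surface $f^{-1}(c)$, and the claim follows.

An open 0-regular map from a compact metric space onto an interval, all of whose fibers
are homeomorphic to one closed surface, is a trivial bundle \cite{HD}.
Applying this over compact subintervals of $(1/2,3/2)$, we get
$Y\setminus\{y_\pm\}\cong S^2\times\R$. Hence $Y$ is the suspension of $S^2$.
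\end{proof}

All families of maps in this paper are continuous jointly in the point and the parameter.
A \emph{smooth family} is a family of smooth maps whose derivatives of all orders are
jointly continuous as well. No smoothness with respect to the parameter is required.

We give $\Diff(S^3)$ the $C^\infty$ topology, but distances and diameters in it always refer
to the uniform metric. We use the following results. Part (1) is due to Moise and Munkres \cite{Mu}.
Parts (2) and (3) combine Hatcher's proof of the Smale conjecture \cite{Ha} with
Cerf's theorem on its consequences \cite[Ch.~III]{Ce}.

\begin{theorem}\label{t:3d}
\begin{enumerate}
\item Every homeomorphism of $S^3$ is a uniform limit of diffeomorphisms.
\item For all $k\ge0$ and $\eta>0$ there is $\de>0$ such that every continuous map
$S^k\to\Diff(S^3)$ with image of diameter less than $\de$ extends to a continuous map of the
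$(k+1)$-disc with image of diameter less than $\eta$.
\item The inclusions $O(4)\to\Diff(S^3)\to\Homeo(S^3)$ are weak homotopy equivalences.
\end{enumerate}
\end{theorem}

The unit sphere of a Euclidean space $V$ is denoted by $S(V)$.

\begin{lemma}\label{l:selection}
For all $k\ge0$ and $\eta>0$ there is $\de>0$ such that the following holds.
Let $V'$ and $V$ be Euclidean vector bundles of rank 4 over a compact polyhedron $P$ of dimension
at most $k$. Let $a_z\co S(V'_z)\to S(V_z)$, $z\in P$, be a family of continuous maps, each at
distance less than $\de$ from some homeomorphism. Then there is a smooth family of diffeomorphisms
$\tilde a_z$ at distance less than $\eta$ from $a_z$.

Furthermore, every smooth family of diffeomorphisms $S(V'_z)\to S(V_z)$ is homotopic, through such
families, to a family of linear isometries.
\end{lemma}

\begin{proof}
Triangulate $P$ so finely that, over each closed simplex, the bundles have isometric
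trivializations in which $a_z$ varies by less than $\de$. By Theorem \ref{t:3d}(1)
we can choose $\tilde a_z$ at the vertices, at distance less than $\de$ from $a_z$.
Suppose that $\tilde a_z$ is defined on the $i$-skeleton and is $\de_i$-close to $a_z$ there.
Its restriction to the boundary of an $(i+1)$-simplex has image of diameter at most $2\de_i+\de$.
By Theorem \ref{t:3d}(2) it extends to the simplex and is $\de_{i+1}$-close to $a_z$, where
$\de_{i+1}\to0$ as $\de,\de_i\to0$. After $k$ steps we get the first assertion.
The second one follows from Theorem \ref{t:3d}(3), again by induction on skeleta.
\end{proof}

If the parameter is a pair $(z,t)$ with $t$ in a compact interval, then a smooth family of diffeomorphisms of spheres can
be made smooth in $t$ as well. One mollifies it in $t$ and projects back to the sphere. This changes the
maps arbitrarily little in the $C^1$ sense, and does not change them well inside an interval where they are independent of $t$.

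Now we construct polar coordinates. Consider the projection
$$
 \{(q,x)\in X\times X: d(q,x)=1\}\to X,\qquad (q,x)\mapsto q .
$$
For $q$ near a given point $o$, the ellipsoid $\{s=1\}$ with foci $o$ and $q$ identifies $S_1(q)$
with $S_1(o)$, continuously in $q$. So the projection is a locally trivial bundle, and its fiber is $S^3$ by Lemma \ref{l:sphere}.
Since $X$ has the homotopy type of a CW complex, Theorem \ref{t:3d}(3) allows us to reduce the structure group to $O(4)$.
Thus there are a Euclidean vector bundle $E\to X$ of rank 4 and a family of homeomorphisms $S(E_q)\to S_1(q)$.

Let $D_r(q)$ be the open ball of radius $r$ centered at the origin of $E_q$.
Extending the above homeomorphisms along rays, we obtain a family of homeomorphisms
\begin{equation}\label{e:exp}
 e_q\co D_{100}(q)\to B_{100}(q),\qquad d(q,e_q(v))=|v|,
\end{equation}
which send radii to rays. We fix $E$ and $e_q$ for the rest of the paper.

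\section{Approximation of transition maps}\label{sec:transition}

The goal of this section is the following proposition.

\begin{proposition}\label{p:transition}
For all $o\in X$ and $\ep>0$ there is a smooth family of embeddings
$\psi_q\co D_2(o)\to E_q$, $q\in\overline B_1(o)$, such that $\psi_o=\id$ and
$$
 |\psi_q(v)-e_q^{-1}e_o(v)|<\ep\qquad\text{for all $v\in D_2(o)$.}
$$
\end{proposition}

All families in this section are parametrized by $Q=\overline B_1(o)$, which is a topological disc.
We trivialize all Euclidean bundles over $Q$ and write $D_r$ for the ball of radius $r$ centered at the origin of $\R^4$.

Call a family of topological embeddings of an open set $U\subset\R^4$ into $\R^4$ \emph{approximable}
if, on every open set with compact closure in $U$, it is a uniform limit of smooth families of embeddings.
Uniform limits and compositions of approximable families are approximable.
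So is the family of inverse maps, on any open set contained in all the images.
For the last assertion one uses the following consequence of degree theory:
a sufficiently small uniform perturbation of an open embedding still covers a given compact part of its image.
This fact is used below without further mention.

\begin{lemma}\label{l:elementary}
A family $g_q$ of homeomorphisms of $\R^4$ is approximable in each of the following cases:
\begin{enumerate}
\item every $g_q$ maps each half-line issuing from the origin to itself;
\item $|g_q(v)|=|v|$ for all $q$ and $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $g_q(t\theta)=r_q(\theta,t)\theta$ for $\theta\in S^3$ and $t\ge0$,
where $r_q$ is continuous and strictly increasing in $t$.
After a uniformly small change near $t=0$ that preserves these properties, we may assume
that $r_q(\theta,t)=ct$ for small $t$, where $c>0$ is a constant.
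Mollify $r_q$ in $\theta$ and $t$, using an even kernel in $t$. The result is smooth, has
positive derivative in $t$, and still equals $ct$ near $t=0$. It defines the desired approximation.

In the second case $g_q(t\theta)=t\,h_{q,t}(\theta)$, where $h_{q,t}$, $t>0$, is a family of homeomorphisms
of $S^3$. Fix $0<t_0<t_1$. By Lemma \ref{l:selection} we can approximate this family for
$t\in[t_0,t_1]$ by a smooth family of diffeomorphisms $\tilde h_{q,t}$. By the second part of the same lemma we can extend
$\tilde h_{q,t}$ to $t\in[0,t_1]$ so that for $t$ near $0$ it is a linear isometry independent of $t$.
Make it smooth in $t$. Then $t\theta\mapsto t\,\tilde h_{q,t}(\theta)$ is a smooth family of diffeomorphisms of
$D_{t_1}$. On $D_{t_0}$ it differs from $g_q$ by at most $2t_0$, and $t_0$ is arbitrarily small.
\end{proof}

Let $a,b\in X$ depend continuously on $q\in Q$ and satisfy $d(a,b)\le3$.
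Let $s$ be the function from Lemma \ref{l:ellipsoid}, let $\sigma\in(0,1)$, and let $Z=\{s\le\sigma\}$.
By Lemma \ref{l:ellipsoid}, $Z$ is a cone over $\{s=\sigma\}$ with vertex $a$, and also with vertex $b$.
Define a homeomorphism $\Lambda=\Lambda^\sigma_{a,b}$ of $X$ as follows. It is the identity outside $Z$, and
for every $y$ with $s(y)=\sigma$ it maps $[by]$ onto $[ay]$ linearly, sending $b$ to $a$.

\begin{lemma}\label{l:step}
The family $e_a^{-1}\Lambda e_b$ is approximable on $D_{10}$.
\end{lemma}

\begin{proof}
For $\theta\in S^3$ and $t\in[\sigma,20]$, let $\alpha(t\theta)$ be the positive multiple of $\theta$ such that
$s(e_b\alpha(t\theta))=t$. Define $\beta(t\theta)$ in the same way with $a$ in place of $b$.
Let $h_t$ be the homeomorphism of $S^3$ such that
$$
 e_b\alpha(t\theta)=e_a\beta(t\,h_t(\theta)),
$$
and put $\gamma(t\theta)=t\,h_t(\theta)$. Extend $\alpha$, $\beta$ and $\gamma$ to $t\le\sigma$ and to $t\ge20$
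by homogeneity of degree one. By Lemma \ref{l:ellipsoid} we obtain three families of homeomorphisms of $\R^4$.
The families $\alpha$ and $\beta$ are of the first type in Lemma \ref{l:elementary}, and $\gamma$ is of the second type.
Since $s\le2d(b,\cdot)$, we have $e_a^{-1}\Lambda e_b=\beta\gamma\alpha^{-1}$ on $D_{10}$.
\end{proof}

The map $\Lambda$ differs from the identity only near $[ab]$, but it moves $b$ to $a$.
To get a map close to the identity we subdivide the segment.
Between consecutive steps we insert a small push that prevents a point from being carried along the whole segment.

\begin{proof}[Proof of Proposition \ref{p:transition}]
Fix a point $p$ with $d(o,p)=2$. Then $1\le d(p,q)\le3$ for all $q\in Q$.
It suffices to show that the family $e_p^{-1}e_q$ is approximable on $D_4$.
Indeed, if $\phi_q$ is a close enough smooth approximation of it on $D_{7/2}$, then
$\psi_q=\phi_q^{-1}\phi_o$ is defined on $D_2$ and has the required properties.

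Let $m$ be a large integer and $\mu=1/(3m)$. Divide $[pq]$ into $m$ equal segments
$I_j=[q_jq_{j+1}]$, $j=0,\dots,m-1$, where $q_0=p$ and $q_m=q$.
For $1\le j\le m-1$ let $\nu_j\in E_{q_j}$ be the unit vector corresponding to $I_j$.
Fix a smooth function $\chi\ge0$ on $\R^4$ with support in $D_\mu$ and $\chi(0)>0$.
Transfer the time one map of the vector field $\chi\nu_j$ to $X$ by means of $e_{q_j}$.
We get a homeomorphism $P_j$ of $X$, supported in $B_\mu(q_j)$, such that
$e_{q_j}^{-1}P_je_{q_j}$ is a smooth family and
$$
 P_j(I_j)\subset I_j\setminus\{q_j\}.
$$
The balls $\overline B_\mu(q_j)$ are pairwise disjoint, and $P_j(I_j)$ is disjoint from $I_i$ and $\overline B_\mu(q_i)$
for all $i<j$.

Let $\Lambda_j=\Lambda^\sigma_{q_j,q_{j+1}}$ and let $Z_j$ be the corresponding solid ellipsoid.
As $\sigma\to0$, the set $Z_j$ shrinks to $I_j$ uniformly in $q$.
Hence we can choose $\sigma$ so that, for all $q\in Q$, we have $\diam Z_j\le4/m$ and
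\begin{equation}\label{e:disjoint}
 P_j(Z_j)\cap\bigl(Z_i\cup\overline B_\mu(q_i)\bigr)=\emptyset\qquad\text{for $i<j$.}
\end{equation}
Define
$$
 H=\Lambda_0\,P_1\,\Lambda_1\,P_2\cdots P_{m-1}\,\Lambda_{m-1}.
$$
All factors are supported in $B_4(q)$, and $B_4(q)\subset B_{7}(q_j)$ for all $j$.
The family $e_p^{-1}He_q$ is the composition of the families
$e_{q_j}^{-1}\Lambda_je_{q_{j+1}}$ and $e_{q_j}^{-1}P_je_{q_j}$. By Lemma \ref{l:step} it is approximable on $D_4$.

We claim that $H$ moves every point by at most $6/m$. Apply the factors to a point
one at a time, from right to left. As long as the point is outside $Z_j$ when $\Lambda_j$ is applied,
it is moved only by the maps $P_j$. They have disjoint supports, so they move it by at most $2\mu$ in total.
Suppose that at some moment $\Lambda_j$ is applied to a point of $Z_j$, and consider the first such moment.
Then $\Lambda_j$ moves the point by at most $4/m$ and keeps it in $Z_j$. If $j\ge1$, the next factor $P_j$ moves it by at most
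$2\mu$, and by \eqref{e:disjoint} all the remaining factors fix it. The total displacement is at most
$4\mu+4/m\le6/m$, as claimed.

Letting $m\to\infty$, we see that $e_p^{-1}e_q$ is a uniform limit of approximable families on $D_4$.
\end{proof}

\section{Cutting off small isotopies}\label{sec:cutoff}

The usual proof of the isotopy extension theorem gives no control of the extension in the $C^0$ sense.
The next proposition provides such control. It is essential that $\ep$ does not depend on
the derivatives of the family.

\begin{proposition}\label{p:cutoff}
Let $W\subset\R^n$ be open, $C\subset W$ compact, and $\eta>0$. Then there is $\ep>0$ with the following property.
Let $Q$ be a closed disc with center $o$, and let $g_q\co W\to\R^n$, $q\in Q$, be a smooth family of embeddings
such that $g_o=\id$ and $|g_q(x)-x|<\ep$ for all $q$ and $x$. Then there is a smooth family of diffeomorphisms $G_q$
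of $\R^n$, supported in a compact subset of $W$, such that
\begin{enumerate}
\item $G_q=g_q$ on $C$;
\item $|G_q(x)-x|<\eta$ for all $x$;
\item if all $g_q$ are equal to the identity on the intersection of $W$ with the ball of radius $\eta$
centered at $x$, then $G_q(x)=x$ for all $q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a compact smooth domain $D\subset W$ containing $C$ in its interior, and let $Y=\partial D$.
Choose a bicollar $Y\times[-3,3]\subset W\setminus C$ of $Y=Y\times\{0\}$, with $Y\times[-3,0]\subset D$, such that
every fiber $\{y\}\times[-3,3]$ has diameter less than $\eta/2$. Fix a Riemannian metric on $Y$ and
the product metric on $Y\times\R$. A map is called \emph{small} if its displacement in this metric is bounded by a
quantity that depends only on these choices and on $\ep$, and tends to zero with $\ep$.
Diffeomorphisms of $\R$ act on $Y\times\R$ through the second factor.

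The first step is to make the family periodic, as in the wrapping construction of \cite{EK}.
Let $T(t)=t+1$. Fix a diffeomorphism $\theta$ of $\R$ equal to $T$ on $(-\infty,-3/4]$ and to the identity on $[3/4,\infty)$.
If $\ep$ is small enough, the map
$$
 k_q=(Tg_qT^{-1})\circ(\theta g_q\theta^{-1})^{-1}\circ g_q
$$
is a small embedding of a neighborhood of $Y\times[0,1]$.
Near $Y\times\{0\}$ we have $\theta g_q\theta^{-1}=Tg_qT^{-1}$, hence $k_q=g_q$ there.
Near $Y\times\{1\}$ we have $\theta g_q\theta^{-1}=g_q$, hence $k_q=Tg_qT^{-1}$ there.
Therefore $k_q|_{Y\times[0,1]}$ extends to a local diffeomorphism $\hat g_q$ of $Y\times\R$ commuting with $T$.
These maps are small and form a smooth family. Moreover $\hat g_o=\id$, and $\hat g_q=g_q$ near $Y\times\{0\}$.

The second step is to pass from $\hat g_q$ to the identity very slowly.
Identify $Q$ with a Euclidean disc so that $o=0$. For a large integer $m$, consider the maps
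$\hat g_{(1-i/m)q}$, $i=0,\dots,m$. By periodicity and compactness, consecutive maps are arbitrarily $C^1$-close if $m$ is large,
uniformly in $q$. Join consecutive maps pointwise by shortest geodesics, with a smooth time parametrization that is constant near the
endpoints. This gives small local diffeomorphisms $\hat g_{q,u}$, $u\in\R$, commuting with $T$ and smooth in $u$, such that
$\hat g_{q,u}=\hat g_q$ for $u\le0$ and $\hat g_{q,u}=\id$ for $u\ge1$. For $L>1$ define
$$
 F_q(y,t)=\hat g_{q,(t-1)/L}(y,t).
$$
The differential of $F_q$ differs by $O(1/L)$ from that of the corresponding map $\hat g_{q,u}$.
By periodicity and compactness, the inverses of the latter differentials are uniformly bounded.
Hence all $F_q$ are local diffeomorphisms if $L$ is large. They are small, equal to $g_q$ near $Y\times\{0\}$,
and equal to the identity for $t\ge L+1$. The number $L$ depends on the family, but this is harmless.

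Finally, let $\kappa$ be a diffeomorphism of $\R$ equal to the identity on $(-\infty,1]$ and such that $\kappa(L+2)=2$.
Put $G_q=g_q$ on $D$, $G_q=\kappa F_q\kappa^{-1}$ on $Y\times[0,3]$, and $G_q=\id$ elsewhere.
This is a local diffeomorphism of $\R^n$ equal to the identity outside a compact set, hence a diffeomorphism.
Property (1) is clear. On $Y\times[0,3]$ the map $G_q$ changes the $Y$-coordinate by a small amount, and the fibers of
the bicollar have diameter less than $\eta/2$. This gives (2) for small $\ep$.
Property (3) needs checking only for $x=(y,t)\in Y\times[0,3]$. In this case all $g_q$ fix the fiber
$\{y\}\times[-3,3]$ pointwise. Then the maps $\hat g_q$, $\hat g_{q,u}$ and $F_q$ fix
$\{y\}\times\R$ pointwise, so $G_q(x)=x$.
\end{proof}

We also need the topological counterpart for a single map, which follows from the deformation theorem of Edwards and Kirby
\cite[Theorem 5.1]{EK}.

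\begin{theorem}\label{t:EK}
Let $W\subset\R^n$ be open, $C\subset W$ compact, and $\eta>0$. Then there is $\ep>0$ such that every topological
embedding $W\to\R^n$ that is $\ep$-close to the inclusion agrees on $C$ with a homeomorphism of $\R^n$ that is
$\eta$-close to the identity.
\end{theorem}

\section{Construction of the smooth structure}\label{sec:smooth}

We prove Theorem \ref{t:smooth} in a stronger form, which is suitable for induction.

\begin{definition}
Let $U\subset X$ be an open set equipped with a smooth structure.
An \emph{$(\ep,\rho)$-frame} on $U$ is a smooth family of embeddings
$h_q\co U\cap B_\rho(q)\to D_{100}(q)$, $q\in X$, such that
$$
 d(e_qh_q(x),x)<\ep\qquad\text{for all $q\in X$ and $x\in U\cap B_\rho(q)$.}
$$
\end{definition}

\begin{proposition}\label{p:frame}
For every $\ep>0$ there is a smooth structure on $X$ that admits an $(\ep,1/2)$-frame.
\end{proposition}

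\begin{proof}
Since $\dim X=4$, we can cover $X$ by finitely many nonempty compact sets of diameter less than $1/100$
and color them with the numbers $1,\dots,5$ so that sets of the same color are disjoint \cite{Os}.
Let $A_j$ be the union of the sets of colors at most $j$, and let $\rho_j=1-j/10$.
We prove the following statement by induction on $j$.

\smallskip
$(*)_j$ \emph{There is an open set $U\supset A_j$ such that, for every $\ep>0$, some smooth structure on $U$ admits an
$(\ep,\rho_j)$-frame.}
\smallskip

For $j=0$ we take $U=\emptyset$, and $(*)_5$ is the proposition.
Assume that $(*)_j$ holds with a set $U$, where $j<5$.
Choose an open set $U'\supset A_j$ with closure in $U$. For every set $K$ of color $j+1$ choose a point $o\in K$ and
an open set $V$ with $K\subset V\subset B_{1/50}(o)$, in such a way that the sets $V$ are pairwise disjoint.
Choose an open set $U^+\supset A_{j+1}$ whose closure lies in the union of $U'$ and the sets $V$.
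All these choices are made before $\ep$. In the rest of the proof, ``close'' refers to a bound that depends only on $\ep$ and the
choices made, and tends to zero with $\ep$.

Take a smooth structure on $U$ with an $(\ep,\rho_j)$-frame $h_q$. We extend both of them from $U'$ to each set $V$
separately. Fix $K$, $o$ and $V$, and put
$$
 Q=\overline B_{\rho_j-1/20}(o),\qquad W=U\cap B_{1/20}(o),\qquad C=\overline{U'\cap V}.
$$
Then $C$ is a compact subset of $W$, and $h_q$ is defined on $W$ for every $q\in Q$.
Moreover, $Q$ contains all points at distance less than $\rho_{j+1}$ from $V$.

We identify $B_2(o)$ with a ball in $E_o=\R^4$ by means of $e_o$, and call the resulting smooth structure standard.
Proposition \ref{p:transition} gives embeddings $\psi_q\co B_2(o)\to E_q$, $q\in Q$, that
are $\ep$-close to $e_q^{-1}$, form a smooth family with respect to the standard structure, and satisfy $\psi_o=\id$.
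The map $h_o\co W\to\R^4$ is close to the inclusion. It is a diffeomorphism from the given structure on $W$ to the
standard structure on its image.

Fix a compact neighborhood $C'$ of $C$ and an open set $W'\supset C'$ with closure in $W$, independently of $\ep$.
For small $\ep$ we have $h_o(C)\subset C'$, and the maps
$$
 g_q=\psi_q^{-1}\circ h_q\circ h_o^{-1},\qquad q\in Q,
$$
are defined on $W'$. They are close to the inclusion and form a smooth family of embeddings for the standard structure. Also $g_o=\id$.
By Proposition \ref{p:cutoff} there is a smooth family of diffeomorphisms $G_q$ of $\R^4$, close to the identity, such that
$G_q=g_q$ on $C'$. By Theorem \ref{t:EK} there is a homeomorphism $H$ of $\R^4$, close to the identity, such that $H=h_o$ on $C$.

Equip $V$ with the pull-back of the standard structure by $H$, and define
$$
 h_q^+=\psi_q\circ G_q\circ H\quad\text{on $V$},\qquad q\in Q.
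$$
On $U'\cap V$ we have $H=h_o$. Hence the new smooth structure agrees there with the given one, and
$$
 h_q^+=\psi_q\circ g_q\circ h_o=h_q\quad\text{on $U'\cap V$.}
$$

Doing this for all sets of color $j+1$ and putting $h_q^+=h_q$ on $U'$, we obtain a smooth structure on $U^+$ and a
smooth family of local diffeomorphisms $h_q^+\co U^+\cap B_{\rho_{j+1}}(q)\to E_q$ such that $e_qh_q^+$ is close to the inclusion.
It remains to check that they are injective. If $h_q^+(x)=h_q^+(x')$, then $x$ and $x'$ are close to each other.
By the choice of $U^+$, for small $\ep$ they lie either both in $U'$ or both in one of the sets $V$.
On each of these sets $h_q^+$ is injective, so $x=x'$.
Since $\ep$ is arbitrarily small, $(*)_{j+1}$ holds with the set $U^+$.
\end{proof}

Proposition \ref{p:frame} proves Theorem \ref{t:smooth} for compact $X$.
The noncompact case was settled at the beginning of Section \ref{sec:spheres}.

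\section{Stability}\label{sec:stability}

In this section we prove Theorem \ref{t:stable}. First we show that a smooth manifold
is determined up to diffeomorphism by a family of charts approximating the maps $e_q$.
Then we construct such a family on a Riemannian manifold close to $X$.

\subsection{Comparison of smooth structures}

\begin{definition}
Let $M$ be a smooth 4-manifold. An \emph{$(\ep,\rho)$-atlas} on $M$ consists of a map $f\co M\to X$ and a smooth family
of embeddings $\Phi_q\co D_\rho(q)\to M$, $q\in X$, such that
\begin{enumerate}
\item $d(f\Phi_q(v),e_q(v))<\ep$ for all $q\in X$ and $v\in D_\rho(q)$;
\item the image of $\Phi_q$ contains $f^{-1}(B_{\rho/2}(q))$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p:compare}
For every $\rho\in(0,1/4]$ there is $\ep=\ep(\rho)>0$ such that the following holds.
Let $N$ be the space $X$ with a smooth structure admitting an $(\ep,1/2)$-frame, and let
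$M$ be a closed connected smooth 4-manifold with an $(\ep,\rho)$-atlas. Then $M$ is diffeomorphic to $N$.
\end{proposition}

\begin{proof}
Let $h_q$ be the frame and $(f,\Phi_q)$ the atlas. As before, ``close'' refers to a bound that tends to zero with $\ep$.
This bound will be independent of $N$, $M$, the frame and the atlas.
The maps
$$
 \Psi_q=\Phi_q\circ h_q\co B_{\rho/2}(q)\to M
$$
form a smooth family of embeddings, and $f\Psi_q$ is close to the inclusion. For small $\ep$, the image of $\Psi_q$ contains
$f^{-1}(B_{\rho/4}(q))$.

Let $\tau=\rho/50$ and $r_j=(10-j)\tau$. Cover $X$ by compact sets of diameter less than $\tau/10$, colored
as in the proof of Proposition \ref{p:frame}, and define $A_j$ accordingly. We prove by induction on $j$
that there is an open set $U\supset A_j$, independent of $\ep$, with the following property.

\smallskip
$(**)_j$ \emph{For small $\ep$ there is a smooth family of diffeomorphisms $G_q$ of $N$, $q\in X$, close to the identity, such that for every
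$x\in U$ the point $\Psi_qG_q(x)$ is the same for all $q\in B_{r_j}(x)$.}
\smallskip

For $j=0$ take $U=\emptyset$ and $G_q=\id$. Assume $(**)_j$, where $j<5$, and choose an open set $U'\supset A_j$ with closure in $U$.
For every set $K$ of color $j+1$ choose $o\in K$ and open sets $V,W$ such that
$$
 K\subset V\subset\overline V\subset W\subset B_{\tau/5}(o)
$$
and the sets $W$ are pairwise disjoint. Let $Q=\overline B_{r_j-\tau/2}(o)$. The maps
$$
 g_q=(\Psi_qG_q)^{-1}\circ\Psi_oG_o,\qquad q\in Q,
$$
are defined on $W$ and form a smooth family of embeddings close to the inclusion. We have $g_o=\id$. By $(**)_j$, all $g_q$
are equal to the identity on $W\cap U$.

Transfer this family to $E_o$ by the smooth chart $h_o$ and apply Proposition \ref{p:cutoff}.
Since $h_o$ is close to $e_o^{-1}$, the two sets in that proposition can be chosen independently of $N$ and $\ep$:
we take a small compact neighborhood of $e_o^{-1}(\overline V)$ and a slightly larger open set with closure in $e_o^{-1}(W)$.
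Returning to $N$, we get a smooth family of diffeomorphisms $\Gamma_q$ of $N$, $q\in Q$, that are close to the identity, supported in $W$,
and equal to $g_q$ on $V$. By part (3) of Proposition \ref{p:cutoff}, they are equal to the identity on $U'$ if $\ep$ is small.
Extend the family to all $q\in X$ by means of a retraction of $X$ onto the disc $Q$.

Let $G_q^+$ be $G_q$ precomposed with the maps $\Gamma_q$ for all sets of color $j+1$.
On $U'$ we have $G_q^+=G_q$. If $x\in V$ and $q\in B_{r_{j+1}}(x)$, then $q\in Q$ and
$$
 \Psi_qG_q^+(x)=\Psi_qG_qg_q(x)=\Psi_oG_o(x),
$$
which does not depend on $q$. Thus $(**)_{j+1}$ holds for the union of $U'$ and the sets $V$.

By $(**)_5$, there is a map $F\co N\to M$ that agrees with $\Psi_qG_q$ on $B_{5\tau}(q)$ for every $q$.
So $F$ is a local diffeomorphism, and it is injective on every ball of radius $5\tau$.
Since $fF$ is close to the identity, $F$ is injective for small $\ep$. Since $N$ is compact and $M$ is connected, $F$ is a diffeomorphism.
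\end{proof}

\subsection{Charts on a nearby Riemannian manifold}

A continuous map $a\co S'\to S$ into a metric space is a \emph{$\beta$-equivalence} if there are a map $b\co S\to S'$,
a homotopy from $ab$ to the identity whose tracks have diameter less than $\beta$, and a homotopy from $ba$ to the identity
whose tracks have $a$-images of diameter less than $\beta$. We use the following case of Jakobsche's
approximation theorem \cite{Ja}: for every $\eta>0$ there is $\beta>0$ such that every $\beta$-equivalence $S^3\to S^3$
is $\eta$-close to a homeomorphism.

\begin{lemma}\label{l:atlas}
Let $i_0,\ep>0$ and $\rho=\min\{1/4,i_0/2\}$. There is $\de>0$ such that every closed connected
Riemannian 4-manifold $M$ with $\inj_M\ge i_0$ and $d_{GH}(M,X)<\de$ has an $(\ep,\rho)$-atlas.
\end{lemma}

\begin{proof}
We write $o(1)$ for quantities that tend to zero with $\de$, uniformly in $M$ and in all points involved.
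Extend the metrics of $X$ and $M$ to a metric $d$ on $X\sqcup M$ in which their Hausdorff distance is less than $\de$.
There are continuous maps $u\co X\to M$ and $f\co M\to X$ that move points by $o(1)$.
To construct them, take fine triangulations of $M$ and $X$; the latter exists by Theorem \ref{t:smooth}.
Send each vertex to a point of the other space at distance less than $\de$. Then extend over the skeleta, using the fact that
metric balls of radius less than $\min\{i_0,1\}$ are contractible in both spaces.

Let $E'=u^*TM$ and let $e'_q=\exp_{u(q)}$. For $x\in X$ and $y\in M$ at distances in $(0,2\rho)$ from $q$ and $u(q)$, respectively,
let $\pi_q(x)\in S(E_q)$ and $\pi'_q(y)\in S(E'_q)$ be the directions of the segments leading to them.
Fix $r_0<\min\{\rho,\ep/4\}$. For $q\in X$ and $r\in[r_0,\rho]$ define
\begin{align*}
 a_{q,r}&\co S(E'_q)\to S(E_q), & a_{q,r}(\xi)&=\pi_q\bigl(fe'_q(r\xi)\bigr),\\
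 b_{q,r}&\co S(E_q)\to S(E'_q), & b_{q,r}(\theta)&=\pi'_q\bigl(ue_q(r\theta)\bigr).
\end{align*}
These maps are well defined for small $\de$, and
\begin{equation}\label{e:near}
 d\bigl(e_q(r\,a_{q,r}(\xi)),e'_q(r\xi)\bigr)=o(1),\qquad
 d\bigl(e'_q(r\,b_{q,r}(\theta)),e_q(r\theta)\bigr)=o(1).
\end{equation}

We claim that $a_{q,r}$ is an $o(1)$-equivalence. By \eqref{e:near}, the points $e'_q(r\xi)$ and $e'_q(r\,b_{q,r}a_{q,r}(\xi))$
are at distance $o(1)$. Join them by the shortest geodesic of $M$ and apply $\pi'_q$. This gives a homotopy from $b_{q,r}a_{q,r}$
to the identity, whose tracks are mapped by $\xi\mapsto e'_q(r\xi)$ to sets of diameter $o(1)$. The function $\pi_q(x)$ is uniformly continuous in $(q,x)$
for $r_0/2\le d(q,x)\le 3\rho/2$. Hence the $a_{q,r}$-images of the tracks have diameter $o(1)$.
The homotopy from $a_{q,r}b_{q,r}$ to the identity is constructed in the same way from segments in $X$.

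By Jakobsche's theorem, each $a_{q,r}$ is $o(1)$-close to a homeomorphism.
Lemma \ref{l:selection}, applied over the polyhedron $X\times[r_0,\rho]$, gives a smooth family of diffeomorphisms
that are $o(1)$-close to $a_{q,r}$. Let $c_{q,r}\co S(E_q)\to S(E'_q)$ be their inverses.
By the second part of that lemma, we can extend the family $c_{q,r}$ to $r\in[0,\rho]$ so that for $r$ near $0$ it consists of linear isometries independent of $r$.
Make it smooth in $r$ by a sufficiently fine mollification, and define
$$
 \Phi_q(r\theta)=e'_q(r\,c_{q,r}(\theta)),\qquad \theta\in S(E_q),\quad 0\le r<\rho .
$$
This is a smooth family of diffeomorphisms from $D_\rho(q)$ onto the balls of radius $\rho$ centered at $u(q)$.
So the second condition in the definition of an atlas holds for small $\de$.
For $r\ge r_0$, the vector $a_{q,r}c_{q,r}(\theta)$ is $o(1)$-close to $\theta$. By \eqref{e:near} it follows that
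$$
 d(f\Phi_q(r\theta),e_q(r\theta))=o(1).
$$
For $r\le r_0$ this distance is at most $2r_0+o(1)$. Hence the first condition holds for small $\de$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{t:stable}}
Let $\ep_0=\min\{\ep(1/4),1/100\}$, where $\ep(\cdot)$ is given by Proposition \ref{p:compare}.
If a smooth structure on $X$ has an $(\ep_0,1/2)$-frame $h_q$, then the maps $h_q^{-1}|_{D_{1/4}(q)}$ and $f=\id$ form an
$(\ep_0,1/4)$-atlas. By Proposition \ref{p:compare}, all smooth structures with $(\ep_0,1/2)$-frames are therefore diffeomorphic to each other.
Such structures exist by Proposition \ref{p:frame}. Fix one of them and denote the resulting smooth manifold by $N_0$.

Given $i_0>0$, let $\rho=\min\{1/4,i_0/2\}$ and $\ep=\min\{\ep_0,\ep(\rho)\}$.
By Proposition \ref{p:frame} there is a smooth structure $N$ on $X$ with an $(\ep,1/2)$-frame, and $N$ is diffeomorphic to $N_0$.
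Let $\de$ be given by Lemma \ref{l:atlas}. Then every closed connected Riemannian 4-manifold $M$ with $\inj_M\ge i_0$ and $d_{GH}(M,X)<\de$
has an $(\ep,\rho)$-atlas. By Proposition \ref{p:compare} it is diffeomorphic to $N$, and hence to $N_0$.
This proves Theorem \ref{t:stable}. \qed

\end{document}
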